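\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{thmC}{Theorem~C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}

\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\J{\mathcal{J}}
\def\one{\mathbf{1}}
\def\ep{\varepsilon}
\def\D{\Delta}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}

\title{Uniform estimates for volumes and plurigenera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
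We prove that the volume of a $\Q$-Gorenstein isolated singularity lies between its normalized log-plurigenera and $L^2$-plurigenera, up to a shift of the degree that depends only on the dimension. The same holds for Fulger's volume of any normal isolated singularity admitting a log-canonical modification. We deduce a local Noether inequality, a gap theorem for singularities that are not Du Bois, and a criterion for log-canonicity involving a single plurigenus.

The method also applies globally. The $m$-th plurigenus of an $n$-dimensional variety of general type equals $\vol(K)\,m^n/n!$ up to a relative error $C_n/m$, and the same estimate holds for each isotypic component under a group of automorphisms. The proofs combine the effective birationality theorem of Hacon, McKernan and Xu with the fact that adjoint sections realize all interior lattice points of an Okounkov body.
\end{abstract}

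\maketitle
\tableofcontents

\section*{Introduction}

Wahl's characteristic number of a surface singularity \cite{Wahl} was extended to all dimensions by Boucksom, de Fernex and Favre \cite{BdFF}, who attached a \emph{volume} $\Vol(X,0)$ to every normal isolated singularity. In the $\Q$-Gorenstein case this number is the growth rate of the plurigenera. A growth rate, however, says nothing about any one term of a sequence. Our main goal is to show that here it does, with an error that is independent of the singularity.

Let $(X,0)$ be a complex normal isolated singularity of dimension $n\ge2$, and let $Y\to X$ be a log-resolution with reduced exceptional divisor $S$. The log-plurigenera \cite{Mora} and the $L^2$-plurigenera \cite{Wat} are
$$
\lambda_m:=\dim\frac{H^0(Y\setminus S,mK_Y)}{H^0(Y,mK_Y+mS)},\qquad
\delta_m:=\dim\frac{H^0(Y\setminus S,mK_Y)}{H^0(Y,mK_Y+(m-1)S)}.
$$
In particular $\delta_1$ is the geometric genus $p_g$. Fulger's volume \cite{Fulg} is $\Vol_F(X,0):=\limsup n!\,\lambda_m/m^n$. It satisfies $\Vol_F\le\Vol$, with equality when $X$ is $\Q$-Gorenstein.

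\begin{thmA}
For each $n\ge2$ there is a positive integer $c=c(n)$ such that every $n$-dimensional $\Q$-Gorenstein normal isolated singularity satisfies
$$
\frac{n!\,\lambda_m}{(m+c)^n}\ \le\ \Vol(X,0)\ \le\ \frac{n!\,\delta_m}{(m-c)^n},
$$
the first inequality for all $m\ge1$ and the second for all $m>c$.

The same inequalities hold with $\Vol_F$ in place of $\Vol$ for every normal isolated singularity admitting a log-canonical modification.
\end{thmA}

The constant does not involve the index, the multiplicity or the number of exceptional divisors. Log-canonical (=lc) modifications exist in the $\Q$-Gorenstein case by \cite{OX}. In general their existence is a case of the existence of good log minimal models, for which we refer to the recent preprints \cite{OAI,HL}. We keep it as a hypothesis, so that nothing below depends on them.

Theorem~A has the following consequences.

\begin{thmB}
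Let $(X,0)$ be an $n$-dimensional normal isolated singularity admitting an lc modification.
\begin{enumerate}
\item[(i)] If $X$ is Cohen--Macaulay and not Du Bois, then $\Vol(X,0)\ge n!/(c+1)^n$.
\item[(ii)] If $rK_X$ is Cartier and $X$ is not lc, then
$$
\Vol(X,0)\,(m-c)^n\le n!\,\delta_m\le\Vol(X,0)\,(m+c+r)^n
$$
for all $m>c$, and
$$
\Vol(X,0)\ge\frac{n!}{(c+r+1)^n}\,p_g .
$$
\item[(iii)] If $K_X$ is Cartier, then $\Vol(X,0)\le C\,p_g$, where $C$ depends only on the embedding dimension.
\item[(iv)] Fix any $m\ge2c$. If $X$ is $\Q$-Gorenstein, then $X$ is lc if and only if $\delta_m\le1$.
\end{enumerate}
\end{thmB}

Ganter \cite{Gan} proved that the non-zero volumes of Gorenstein surface singularities are bounded away from zero. It was asked in \cite{BdFF} whether this remains true in higher dimensions, and Y.~Zhang \cite{Zha} answered affirmatively. Parts (i) and (ii) strengthen his theorem in two directions. The first makes no assumption on $K_X$. The second replaces the gap by a Noether-type inequality, linear in $p_g$. For criteria in the spirit of (iv) in dimension two, see \cite{Oku}.

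Our approach also yields a global statement. For cones over canonically polarized manifolds it is closely related to Theorem~A, but it holds for all varieties of general type, and equivariantly.

\begin{thmC}
For each $n\ge1$ there is a positive integer $c'=c'(n)$ with the following property. Let $V$ be a smooth projective $n$-fold of general type, $G$ a (necessarily finite) group of birational automorphisms of $V$, and $\rho$ an irreducible representation of $G$. Then the multiplicity $\mu_m(\rho)$ of $\rho$ in $H^0(V,mK_V)$ satisfies
$$
\frac{\dim\rho}{|G|}\,\vol(K_V)\frac{(m-c')^n}{n!}\ \le\ \mu_m(\rho)\ \le\ \frac{\dim\rho}{|G|}\,\vol(K_V)\frac{(m+c')^n}{n!},
$$
the first inequality for all $m>c'$ and the second for all $m\ge1$.
\end{thmC}

For curves this follows from the Chevalley--Weil formula. In any dimension, the case $m=1$, $G=1$ recovers the existence of Noether inequalities \cite{CJ}. Applied to the trivial representation with $m=c'+1$, the theorem recovers the linear bound on $|G|$ of \cite{HMX13}. Effective upper bounds for the number of sections of a line bundle are classical, see \cite{KM83,YZ}. The main point of Theorem~C is the lower bound, which has the exact leading coefficient and an error linear in the volume, even though the Cartier indices of the canonical models are unbounded.
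$$
***
$$
Let us explain the method. Okounkov bodies \cite{LM,KK} bound the number of sections of a divisor $N$ from above by the number of lattice points in a convex body $\D(N)$. In general there is no control on which lattice points come from sections. On a toric variety, however, the \emph{interior} lattice points correspond to the sections of $K+N$. We show that one half of this correspondence persists on every smooth projective variety: each interior lattice point of $\D(N)$ is realized by a section of $K+N$.

Pluricanonical forms of degree $m$ are sections of $mK$, and also adjoint sections for $(m-1)K$. Their number is thus trapped between two lattice point counts. Both counts are close to a volume as soon as the body contains a cube of definite size, and such a cube is supplied by effective birationality \cite{HMX14}.

For an isolated singularity we use one unbounded convex set for each exceptional divisor of the lc modification. We only find a cube of codimension one, since the order of the pole of a form is not under uniform control. This is compensated by a monotonicity property in the missing direction, which is the reason why $\lambda_m$ and $\delta_m$ appear on opposite sides in Theorem~A.

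Lifting sections along a flag by vanishing theorems is a standard technique. Okounkov bodies have been related to adjoint systems and to local positivity in \cite{KL,AI,WN}, and to local volumes in \cite{Fulg}.
$$
***
$$
The scope of these results is quantitative. They do not decide whether the volume of a $\Q$-Gorenstein singularity is an invariant of its contact link, which would be the full analogue of Wahl's topological invariance. Nor do they classify the singularities with endomorphisms studied in \cite{BdFF}. Our constants are explicit only in terms of those of \cite{HMX14}.

The paper is organized as follows. In \S\ref{sec:flags} we prove the interpolation theorem for adjoint sections. Theorem~C is proved in \S\ref{sec:global} and Theorem~A in \S\ref{sec:local}. Finally \S\ref{sec:compare} contains the proof of Theorem~B and some examples.

\section{Adjoint sections and lattice points}\label{sec:flags}

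We work over $\C$. In this section $V$ is a smooth variety of dimension $d$ which is projective over an affine variety. We write $|P|$ for the Lebesgue measure of a convex set $P$ and $P^\circ$ for its interior. We order $\Q^d$ lexicographically and set $\one:=(1,\dots,1)$.

\subsection{Flags}
By a \emph{flag} on $V$ we mean a chain
$$
V=F_0\supset F_1\supset\dots\supset F_d
$$
where $F_i$ is a smooth irreducible closed subvariety of codimension $i$ for $i<d$, and $F_d$ is a non-empty \emph{finite set}. Each $x\in F_d$ defines a linear map $\nu_x$ from $\Q$-divisors to $\Q^d$, by the following recursion. Write $D=aF_1+D'$ with $F_1$ not contained in the support of $D'$, and set
$$
\nu_x(D):=\big(a,\nu_x(D'|_{F_1})\big).
$$
On a curve, $\nu_x(D)$ is the coefficient of $x$ in $D$. Effective divisors are sent to vectors with non-negative entries. We write $\nu(D)$ when the value does not depend on $x$.

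For a non-zero rational section $s$ of a line bundle $L$, we obtain the usual flag valuation $\nu_x(s):=\nu_x(\dv s)$. Let $W$ be a vector space of such sections and let $\beta\in\Z^d$. We denote by $\gr_\beta W$ the quotient of $\{s\in W:\min_x\nu_x(s)\ge\beta\}$ by $\{s\in W:\min_x\nu_x(s)>\beta\}$. Taking leading coefficients gives an injection
\begin{equation}\label{eq:leading}
\gr_\beta W\hookrightarrow\bigoplus_{x\in F_d}\Big(L\otimes\bigotimes_{i=1}^dN_{F_i/F_{i-1}}^{-\beta_i}\Big)\Big|_x .
\end{equation}
We say that $\gr_\beta W$ is \emph{full} if this map is onto.

\subsection{Interpolation}

\begin{thm}\label{thm:interp}
Let $N$ be a divisor and $D$ an effective $\Q$-divisor on $V$ such that $N-D$ is ample. Assume that $\nu_x(D)=\alpha$ for all $x\in F_d$, where $\alpha$ has positive integer entries. Then $\gr_{\alpha-\one}H^0(V,K_V+N)$ is full.
\end{thm}

\begin{proof}
We prove by induction on $d$ a more precise statement: for all small enough rational $\ep>0$, any prescribed leading coefficients are attained by a section of
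$$
\O_V(K_V+N)\otimes\J((1-\ep)D),
$$
where $\J$ denotes the multiplier ideal. The induction starts with the finite set $F_d$, on which there is nothing to prove.

Set $F:=F_1$ and $a:=\alpha_1$. Write $D=aF+D'$ and $N=aF+N'$. Then $D'$ is effective and contains no component of $F$, and $N'-D'$ is ample. The inductive hypothesis therefore applies to $N'|_F$ and $D'|_F$. For small $\ep$ it yields a section
$$
s_F\in H^0\big(F,\O_F(K_F+N'|_F)\otimes\J((1-\ep)D'|_F)\big)
$$
with the prescribed leading coefficients at $(\alpha_2-1,\dots,\alpha_d-1)$. We may also assume that $N'-(1-\ep)D'$ is ample.

Let $\mu\colon V'\to V$ be a log-resolution of $F+D'$, let $F'$ be the strict transform of $F$, and set
$$
M:=\mu^*N'-\lfloor(1-\ep)\mu^*D'\rfloor.
$$
Rounding commutes with restriction to $F'$, so $s_F$ is a section of $K_{F'}+M|_{F'}$. The Kawamata--Viehweg theorem gives $H^1(V',K_{V'}+M)=0$. Hence $s_F$ lifts to a section $s$ of $K_{V'}+F'+M$.

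Since $a$ is a positive integer and $F'$ does not appear in $\mu^*D'$, we have
$$
\lfloor(1-\ep)\mu^*D\rfloor\le a\mu^*F-F'+\lfloor(1-\ep)\mu^*D'\rfloor,
$$
that is, $F'+M\le\mu^*N-\lfloor(1-\ep)\mu^*D\rfloor$. We may thus view $s$ as a section of $\O_V(K_V+N)\otimes\J((1-\ep)D)$. As such it vanishes to order at least $a-1$ along $F$, and its term of order $a-1$ is $s_F$.
\end{proof}

\begin{cor}\label{cor:interp}
Let $N$ be a divisor on $V$, and let $B,D_0,\dots,D_d$ be effective $\Q$-divisors such that $N-B$ is ample and $D_k\sim_\Q N$ for all $k$. Assume that $\nu_x(B)$ and the $\nu_x(D_k)$ do not depend on $x$. If $\alpha\in\Z^d$ lies in the interior of the simplex spanned by the $\nu(D_k)$, then $\gr_{\alpha-\one}H^0(V,K_V+N)$ is full.
\end{cor}

\begin{proof}
The simplex is contained in $\R_{\ge0}^d$, so the entries of $\alpha$ are positive. For a small rational $\eta>0$ we can write
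$$
\alpha=\eta\,\nu(B)+(1-\eta)\sum_kt_k\,\nu(D_k)
$$
with rational $t_k\ge0$ of sum $1$. Set $D:=\eta B+(1-\eta)\sum t_kD_k$. Then $N-D\sim_\Q\eta(N-B)$ is ample, and Theorem~\ref{thm:interp} applies.
\end{proof}

\subsection{Counting lattice points}

\begin{lem}\label{lem:count}
Let $P\subset\R^d$ be convex and let $Q$ be a translate of $[0,1]^d$. Then
$$
\#(P\cap\Z^d)\le|P+Q|\qquad\text{and}\qquad\#\big((P+Q)\cap\Z^d\big)\ge|P|.
$$
\end{lem}

\begin{proof}
The cubes $\alpha+Q$ with $\alpha\in P\cap\Z^d$ lie in $P+Q$ and have disjoint interiors, which gives the first inequality. For each $y\in P$ the cube $y+Q$ contains a lattice point. So $P$ is covered by the cubes $\alpha-Q$ with $\alpha\in(P+Q)\cap\Z^d$, which gives the second.
\end{proof}

We shall combine this with the following facts. For a convex set $\D$ and $s,t>0$ we have
\begin{equation}\label{eq:convex}
s\D+t\D=(s+t)\D,\qquad s\D^\circ+t\D\subset(s+t)\D^\circ.
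\end{equation}
Moreover, if $\Sigma_d$ is the simplex with vertices $0,e_1,\dots,e_d$, then $d\,\Sigma_d$ contains $[0,1]^d$.

\subsection{Flags adapted to a linear system}\label{sec:adapted}
Assume that $V$ is projective, and consider a base-point free linear system on $V$ whose image has dimension $d$. Let $M_0,\dots,M_d$ be general members. By Bertini's theorems, $F_i:=M_1\cap\dots\cap M_i$ is smooth and irreducible for $i<d$. The intersection $M_1\cap\dots\cap M_d$ is reduced, finite and non-empty, and it avoids $M_0$ as well as any proper closed subset given in advance. Taking for $F_d$ a non-empty subset of it, we obtain a flag such that
\begin{equation}\label{eq:adapted}
\nu(M_0)=0,\qquad\nu(M_j)=e_j\quad(1\le j\le d).
\end{equation}

The linear systems we use are provided by the following result. The \emph{standard coefficients} are $1$ and the numbers $1-1/k$ with $k\ge1$ an integer.

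\begin{thm}\label{thm:HMX}\cite[Theorem~1.3]{HMX14}
For each $d\ge1$ there is a positive integer $b_d$ with the following property. If $(T,\Theta)$ is a projective lc pair of dimension $d$ with standard coefficients and $K_T+\Theta$ is big, then the linear system of $\lfloor b_d(K_T+\Theta)\rfloor$ defines a birational map.
\end{thm}

\section{Varieties of general type}\label{sec:global}

In this section $V$ and $G$ are as in Theorem~C. We set $b:=b_n$ and $\kappa:=nb$.

\subsection{The invariant Okounkov body}
Since $G$ acts on the canonical model, we may assume after an equivariant resolution that it acts biregularly on $V$. Let $f\colon V\to T:=V/G$ be the quotient. By the ramification formula $K_V=f^*(K_T+\Theta)$, where $(T,\Theta)$ is klt with standard coefficients, and
$$
H^0(V,bK_V)^G=H^0\big(T,\lfloor b(K_T+\Theta)\rfloor\big).
$$
By Theorem~\ref{thm:HMX} these invariant forms define a generically finite map. After further equivariant blow-ups, their divisors are of the form $M+\Phi$, where $\Phi$ is fixed and $M$ moves in a base-point free system.

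We choose a flag as in \S\ref{sec:adapted}, taking for $F_n$ a single free $G$-orbit. The flag is $G$-invariant, so $\nu_x$ is independent of $x$ on $G$-invariant divisors. Let $\D\subset\R^n$ be the closure of
$$
\big\{\nu(s)/m\ :\ m\ge1,\ 0\ne s\in H^0(V,mK_V)^G\big\}.
$$
This set is convex, because invariant forms can be multiplied. By \eqref{eq:adapted} the set $b\D$ contains $\nu(\Phi)+\Sigma_n$. Hence $\kappa\D$ contains a translate of the unit cube.

The group $G$ permutes the summands on the right-hand side of \eqref{eq:leading} simply transitively. Each $\gr_\beta H^0(V,mK_V)$ is thus a submodule of the regular representation $\C[G]$.

\begin{prop}\label{prop:global}
\begin{enumerate}
\item[(i)] If $\gr_\beta H^0(V,mK_V)\ne0$, then $\beta\in m\D$.
\item[(ii)] If $m\ge2$ and $\alpha\in(m-1)\D^\circ\cap\Z^n$, then $\gr_{\alpha-\one}H^0(V,mK_V)\simeq\C[G]$.
\end{enumerate}
\end{prop}

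\begin{proof}
(i) By transitivity, for each $x\in F_n$ the elements of $\gr_\beta$ whose coefficient at $x$ vanishes form a proper subspace. So there is a form $s$ with $\nu_x(s)=\beta$ for all $x$. The product $\prod_{g\in G}g^*s$ is invariant, of degree $m|G|$ and valuation $|G|\beta$.

(ii) By density, there are $G$-invariant effective $\Q$-divisors $D_0,\dots,D_n\sim_\Q(m-1)K_V$ whose valuations span a simplex containing $\alpha$ in its interior. Since $K_V$ is big, there is an effective $\Q$-divisor $B$ with $(m-1)K_V-B$ ample, and we may average it over $G$. We conclude by Corollary~\ref{cor:interp}.
\end{proof}

\subsection{Proof of Theorem~C}
By complete reducibility, $H^0(V,mK_V)$ is isomorphic as a $G$-module to the sum of its graded pieces. Proposition~\ref{prop:global} therefore gives
$$
\#\big((m-1)\D^\circ\cap\Z^n\big)\le\frac{\mu_m(\rho)}{\dim\rho}\le\#(m\D\cap\Z^n),
$$
where we assume $m\ge2$ on the left. Since $\kappa\D$ contains a unit cube, Lemma~\ref{lem:count} and \eqref{eq:convex} yield
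$$
(m-1-\kappa)^n\,|\D|\le\frac{\mu_m(\rho)}{\dim\rho}\le(m+\kappa)^n\,|\D|,
$$
the first inequality for $m>\kappa+1$. In particular $|\D|$ is finite. Multiply by $(\dim\rho)^2$, sum over $\rho$ and let $m\to\infty$. We find $\vol(K_V)=n!\,|G|\,|\D|$, and the theorem follows with $c':=\kappa+1$.\qed

\subsection{Uniform Fujita approximation}
The same argument controls the degrees of pluricanonical images.

\begin{cor}
For $m>2c'$, the image of $V$ under $|mK_V|$ has dimension $n$ and degree at least $\vol(K_V)(m-2c')^n$.
\end{cor}

\begin{proof}
Take $G=1$ and set $A:=(m-1)\D^\circ\cap\Z^n$. Choose $p$ such that $2\kappa\D$ contains $p+[-1,1]^n$. If $y\in(m-1-2\kappa)\D^\circ$, then $A$ contains the vertices of a unit lattice cube containing $y+p$. So the differences of elements of $A$ generate $\Z^n$, and the convex hull of $A$ has measure at least $(m-1-2\kappa)^n|\D|$.

By \cite{Kho}, the number of sums of $k$ elements of $A$ is asymptotic to $k^n$ times that measure. By Proposition~\ref{prop:global}(ii), this number bounds from below the dimension of the span of the products of $k$ sections of $mK_V$. That dimension is the Hilbert function of the image.
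\end{proof}

\section{Normal isolated singularities}\label{sec:local}

From now on $X$ is a normal affine variety of dimension $n\ge2$, smooth away from a point $0$. We set $b:=b_{n-1}$ and $\kappa:=(n-1)b$.

\subsection{Log-canonical modifications}

\begin{defi}
An \emph{lc modification} of $X$ is a projective birational morphism $g\colon Z\to X$ from a normal variety, which is an isomorphism over $X\setminus\{0\}$, such that $(Z,E)$ is lc and $K_Z+E$ is ample. Here $E=E_1+\dots+E_\ell$ is the reduced exceptional divisor, which may be zero.
\end{defi}

We fix such a modification. Let $T_i$ be the normalization of $E_i$. By adjunction we have $(K_Z+E)|_{T_i}=K_{T_i}+\Theta_i$, where $(T_i,\Theta_i)$ is lc with standard coefficients \cite[\S\S3.3 and 4.1]{Kol}. Theorem~\ref{thm:HMX} thus applies to $(T_i,\Theta_i)$.

Choose a projective birational morphism $\mu\colon Y\to Z$ such that $\pi:=g\circ\mu$ is a log-resolution of $(X,0)$. Let $S$ be its reduced exceptional divisor and let $S_i$ be the strict transform of $E_i$. We may assume that the map defined by $\lfloor b(K_{T_i}+\Theta_i)\rfloor$ is a morphism on $S_i$ for each $i$. Since $(Z,E)$ is lc, the $\mu$-exceptional $\Q$-divisor
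$$
\Gamma:=K_Y+S-\mu^*(K_Z+E)
$$
is effective.

Set $R_m:=H^0(Y\setminus S,mK_Y)$. For a non-zero form $\omega\in R_m$ we write
$$
D(\omega):=\dv_Y(\omega)+mS,\qquad o_i(\omega):=\ord_{S_i}D(\omega)\quad(1\le i\le\ell).
$$
By definition $\lambda_m$ is the codimension in $R_m$ of the space of forms with $D(\omega)\ge0$, and $\delta_m$ is that of the space of forms with $D(\omega)\ge S$. We have $D(\omega)=\mu^*(\dv_Z(\omega)+mE)+m\Gamma$, so that
\begin{equation}\label{eq:logreg}
D(\omega)\ge0\iff o_i(\omega)\ge0\text{ for all }i.
\end{equation}

\subsection{The convex sets attached to the exceptional divisors}
Fix $i$. We apply \S\ref{sec:adapted} to the above base-point free system on $S_i$, choosing a single point as the last term. Together with $Y\supset S_i$ this defines a flag on $Y$. Let $\nu^i$ be its valuation. The first entry of $\nu^i(D(\omega))$ is $o_i(\omega)$.

\begin{defi}
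We denote by $\D_i\subset\R^n$ the closure of the set of vectors $\nu^i(D(\omega))/m$, where $m\ge1$ and $\omega$ ranges over the non-zero forms in $R_m$ such that $o_j(\omega)\ge0$ for all $j>i$.
\end{defi}

The set $\D_i$ is convex, since the condition on $\omega$ is stable under products. We write $y_1$ for the first coordinate on $\R^n$.

\begin{lem}\label{lem:shape}
\begin{enumerate}
\item[(i)] There is a vector $u$ with $u_1>0$ such that $\D_i+\R_{\ge0}u\subset\D_i$.
\item[(ii)] The slice $\kappa\D_i\cap\{y_1=0\}$ contains a translate of $\{0\}\times[0,1]^{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $h\ne0$ be a regular function on $X$ vanishing at $0$, and set $u:=\nu^i(\dv_Yh)$. If $\omega$ is a form as in the definition of $\D_i$, then so is $h^k\omega^l$ for all $k\ge0$ and $l\ge1$. The claim follows.

(ii) Let $M_0,\dots,M_{n-1}$ be the divisors on $S_i$ that define the flag, and let $\nu'$ be the valuation of the flag on $S_i$. There is a fixed effective $\Q$-divisor $\Phi$ such that each $(M_j+\Phi)/b$ is the pull-back of an effective $\Q$-divisor $C_j\sim_\Q K_{T_i}+\Theta_i$.

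Choose $q$ such that $H:=q(K_Z+E)$ is Cartier. Since $H$ is ample, for some $k_0$ there is a non-zero section $\tau$ of $k_0H$ on $E_i$ that lies in the conductor of $T_i\to E_i$. For $k$ sufficiently divisible, $kqC_j$ is the divisor of a section of $kH$ on $T_i$. Its product with $\tau$ descends to $E_i$. For $k$ large the product extends to $Z$, by Serre vanishing.

We obtain in this way forms $\omega_k$ of degree $m_k=(k+k_0)q$ with $D(\omega_k)\ge0$ and
$$
\nu^i(D(\omega_k))=\Big(0,\ \tfrac{kq}{b}\,\nu'(M_j+\Phi)+\nu'(\tau)\Big)+m_k\,\nu^i(\Gamma).
$$
The first entry of $\nu^i(\Gamma)$ is zero, because $\Gamma$ is $\mu$-exceptional. Divide by $m_k$ and let $k\to\infty$. By \eqref{eq:adapted}, the slice $b\D_i\cap\{y_1=0\}$ contains a translate of $\{0\}\times\Sigma_{n-1}$, and (ii) follows.
\end{proof}

The next result is the local counterpart of Proposition~\ref{prop:global}.

\begin{prop}\label{prop:local}
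We have
\begin{align*}
\lambda_m&\le\sum_i\#\big(m\D_i\cap\Z^n\cap\{y_1\le-1\}\big)&&(m\ge1),\\
\delta_m&\ge\sum_i\#\big((m-1)\D_i^\circ\cap\Z^n\cap\{y_1\le0\}\big)&&(m\ge2).
\end{align*}
\end{prop}

\begin{proof}
Let $U_i\subset R_m$ be the space of forms with $o_j\ge0$ for all $j>i$. Then $U_0\subset\dots\subset U_\ell=R_m$, and $\lambda_m=\dim U_\ell/U_0$ by \eqref{eq:logreg}. The graded pieces of $\nu^i$ have dimension at most one. Hence $\dim U_i/U_{i-1}$ is the number of vectors $\nu^i(D(\omega))$ with $\omega\in U_i$ and negative first entry. These vectors lie in $m\D_i$, which proves the first inequality.

Now let $W_i\subset R_m$ be the space of forms with $o_j\ge1$ for all $j>i$. Every form with $D(\omega)\ge S$ lies in $W_0$, so
$$
\delta_m\ge\sum_i\dim W_i/W_{i-1}.
$$
Fix $i$ and a lattice point $\alpha\in(m-1)\D_i^\circ$. By density we can choose forms $\omega_0,\dots,\omega_n$ as in the definition of $\D_i$, of degrees $m_k$, such that the valuations of the $\Q$-divisors
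$$
D_k:=\frac{m-1}{m_k}\,D(\omega_k)\sim_\Q(m-1)(K_Y+S)
$$
span a simplex containing $\alpha$ in its interior. The negative part of $D_k$ is supported on components of $S$ other than the $S_j$ with $j>i$. So there is an integral divisor $P$, supported on those components, such that $D_k+P\ge0$ for all $k$.

Set $N:=(m-1)(K_Y+S)+P$. Since $Y$ is birational over the affine variety $X$, the divisor $N$ is linearly equivalent to the sum of an ample and an effective divisor. We may thus apply Corollary~\ref{cor:interp} to $N$, the $D_k+P$ and the lattice point $\alpha+\nu^i(P)$. It yields a section of $K_Y+N$, that is, a form $\omega_\alpha\in R_m$ with
$$
D(\omega_\alpha)-S+P\ge0,\qquad\nu^i\big(D(\omega_\alpha)-S+P\big)=\alpha+\nu^i(P)-\one.
$$
The first condition shows that $\omega_\alpha\in W_i$. The second reads
$$
\nu^i(D(\omega_\alpha))=\alpha+\nu^i(S)-\one,
$$
and in particular $o_i(\omega_\alpha)=\alpha_1$.

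The forms $\omega_\alpha$ with $\alpha_1\le0$ have distinct valuations, so any non-trivial linear combination of them has $o_i\le0$. They are therefore linearly independent modulo $W_{i-1}$, which proves the second inequality.
\end{proof}

\subsection{Proof of Theorem~A}
Set
$$
v:=\sum_i\big|\D_i\cap\{y_1\le0\}\big|\in[0,\infty].
$$
For $t>0$ and $s\in\R$, let $\varphi_t(s)$ be the sum over $i$ of the $(n-1)$-dimensional measures of the slices $t\D_i\cap\{y_1=-s\}$. Define $\varphi_t^\circ(s)$ in the same way using the interiors $\D_i^\circ$. By Lemma~\ref{lem:shape}(i), both functions are non-increasing in $s$. Both have integral $t^nv$ over $[0,\infty)$. Hence
\begin{equation}\label{eq:sumint}
\sum_{k\ge1}\varphi_t(k)\le t^nv\le\sum_{k\ge0}\varphi_t^\circ(k).
\end{equation}

We now apply Lemma~\ref{lem:count} in each hyperplane $\{y_1=-k\}$, using \eqref{eq:convex} and the cube of Lemma~\ref{lem:shape}(ii). Proposition~\ref{prop:local} then gives
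\begin{equation}\label{eq:slices}
\lambda_m\le\sum_{k\ge1}\varphi_{m+\kappa}(k),\qquad\delta_m\ge\sum_{k\ge0}\varphi^\circ_{m-1-\kappa}(k),
\end{equation}
the second inequality for $m>\kappa+1$. Together with \eqref{eq:sumint} this yields
$$
\lambda_m\le(m+\kappa)^n\,v,\qquad\delta_m\ge(m-1-\kappa)^n\,v.
$$
In particular $v$ is finite. Moreover
$$
0\le\delta_m-\lambda_m\le h^0\big(S,m(K_Y+S)|_S\big)=O(m^{n-1}),
$$
so letting $m\to\infty$ shows that $n!\,v=\Vol_F(X,0)$. This proves the second assertion of the theorem, with
$$
c:=\kappa+1=(n-1)b_{n-1}+1.
$$
If $X$ is $\Q$-Gorenstein, then an lc modification exists by \cite{OX}, and $\Vol=\Vol_F$ by \cite[\S5.2]{BdFF}. The first assertion follows.\qed

\medskip

The term $k=0$ in \eqref{eq:slices} gives a lower bound that does not involve the size of the volume.

\begin{cor}\label{cor:lower}
If $\Vol_F(X,0)>0$, then $\delta_m\ge\big(\frac{m-c}{c-1}\big)^{n-1}$ for all $m>c$.
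\end{cor}

\begin{proof}
Since $v>0$, some $\D_i$ has interior points with $y_1<0$. By Lemma~\ref{lem:shape}(i), the hyperplane $\{y_1=0\}$ then meets $\D_i^\circ$. So its slices with $\D_i$ and with $\D_i^\circ$ have the same measure, which is at least $\kappa^{1-n}$ by Lemma~\ref{lem:shape}(ii). We conclude by \eqref{eq:slices}.
\end{proof}

\section{Comparison with other invariants}\label{sec:compare}

\subsection{Proof of Theorem~B}
We first compare the two kinds of plurigenera. The notation is that of \S\ref{sec:local}.

\begin{lem}\label{lem:shift}
If $rK_X$ is Cartier and $X$ is not lc, then $\delta_m\le\lambda_{m+r}$ for all $m\ge1$.
\end{lem}

\begin{proof}
Write $K_Z+E=g^*K_X-F$. The exceptional $\Q$-divisor $F$ is anti-ample, and it is non-zero because $X$ is not lc. By the negativity lemma \cite[Lemma~3.39]{KoMo}, it is effective with support $g^{-1}(0)$. So $\mu^*F$ has a positive coefficient along every component of $S$.

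After shrinking $X$, choose a generator $\theta$ of $\O_X(rK_X)$. Multiplication by $\theta$ identifies $R_m$ with $R_{m+r}$. It is therefore enough to show that $D(\omega\theta)\ge0$ implies $D(\omega)\ge S$.

Let $C$ be the divisor of $\omega$ on $X$, which is $\Q$-Cartier. If $D(\omega\theta)\ge0$, then $g^*C\ge(m+r)F$. Hence
$$
D(\omega)=\pi^*C+m(\Gamma-\mu^*F)\ge r\mu^*F.
$$
Since $D(\omega)$ has integer coefficients, we get $D(\omega)\ge S$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
(i) By \cite{KSS}, a normal Cohen--Macaulay singularity is Du Bois if and only if $\pi_*\O_Y(K_Y+S)=\O_X(K_X)$, that is, $\lambda_1=0$. We conclude by Theorem~A with $m=1$ and the inequality $\Vol\ge\Vol_F$ of \cite{Fulg}.

(ii) This follows from Theorem~A and Lemma~\ref{lem:shift}. The upper bound on $\delta_m$ holds for all $m\ge1$, and the case $m=1$ is the inequality for $p_g$.

(iii) Write $\pi_*\O_Y(K_Y)=J\cdot\O_X(K_X)$, so that the ideal $J$ has colength $p_g$. A product of $m$ regular $n$-forms on $Y$ is regular, so $\delta_m\le\dim\O_X/J^m$. If $p_g=0$, then $\Vol(X,0)=0$ by Theorem~A.

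Otherwise write $\O_{X,0}$ as a quotient of a regular local ring $A$ whose dimension $e$ is the embedding dimension. Let $I\subset A$ be the preimage of $J$. It contains a parameter ideal $\mathfrak q$ with the same multiplicity, and this multiplicity is at most $e!\,\dim A/I=e!\,p_g$ by Lech's inequality \cite{Lech}. Thus
$$
\delta_m\le\dim A/\mathfrak q^m\le\binom{m+e-1}{e}\,e!\,p_g.
$$
We conclude by Theorem~A with $m=c+1$.

(iv) If $X$ is lc, then $\delta_m\le1$ for all $m$ by \cite[\S6.3]{Ish}. If it is not, then $\Vol_F(X,0)=\Vol(X,0)>0$ by \cite[Theorem~A]{BdFF}, and Corollary~\ref{cor:lower} gives $\delta_m>1$ for all $m\ge2c$.
\end{proof}

\subsection{Examples}

\begin{eg}
The roles of $\lambda_m$ and $\delta_m$ in Theorem~A cannot be exchanged. Let $X$ be the cone over a curve $C$ of genus $\gamma\ge2$, polarized by a line bundle $L$ of degree $d$. Then $\Vol(X,0)=\Vol_F(X,0)=(2\gamma-2)^2/d$ and
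$$
\lambda_m=\sum_{k\ge1}h^0(mK_C-kL),\qquad\delta_m=\sum_{k\ge0}h^0(mK_C-kL).
$$
Fix $m$ and let $L$ run through large multiples of $K_C$, so that $X$ is $\Q$-Gorenstein. Then $\lambda_m=0$ and $\delta_m=h^0(mK_C)$, while the volume is positive and tends to zero. This also shows that the dependence on $r$ in Theorem~B(ii) is necessary.
\end{eg}

\begin{eg}
Outside the $\Q$-Gorenstein case, the second inequality of Theorem~A fails for $\Vol$. Indeed, a cone over $C\times\P^1$ has positive volume and $\delta_m=0$ for all $m$, see \cite[\S5.2]{BdFF}.
\end{eg}

\begin{eg}
The constant $c(n)$ must grow at least doubly exponentially. Let $2,3,7,43,\dots$ be Sylvester's sequence $s_0,s_1,\dots$, and set $d:=s_0\cdots s_n$. The hypersurface
$$
z_0^{s_0}+\dots+z_n^{s_n}=0
$$
is weighted homogeneous of degree $d$ for the weights $w_j=d/s_j$, and $d-\sum w_j=1$. It is therefore not lc. By \cite{TW} its volume is
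$$
\Big(d-\sum_jw_j\Big)^n\frac{d}{\prod_jw_j}=d^{1-n},
$$
which is $1/42$ for $n=2$. Since $p_g\ge1$, Theorem~B(ii) forces $(c+2)^n\ge n!\,d^{n-1}$.
\end{eg}

\end{document}
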